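# The four beta–gamma polymers converge to the directed landscape: Baik–Rains limits and exact variance asymptotics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chaumont and Noack proved that the free energy of the stationary log-gamma, strict-weak, beta and inverse-beta polymers has variance of order $N^{2/3}$. For all four models and all parameters, we find the exact asymptotics of the variance, prove convergence to the Baik–Rains law with all moments, and find the limit law of the position of the path. These results follow from convergence of each model to the directed landscape. In particular, we prove the Tracy–Widom limit predicted by Thiery and Le Doussal for the inverse-beta polymer. The proof transfers the known scaling limit of the O'Connell–Yor polymer from one model to the next by star–triangle relations.

## 1. Introduction

### 1.1 The models

Write $\gamma_a$ for a Gamma$(a,1)$ variable and $b$ for a Beta$(\mu,\beta)$ variable, where $\mu,\beta>0$. Attach i.i.d. pairs $(Y^1_x,Y^2_x)$ to the points $x\in\mathbb Z^2$, with $Y^i_x$ the weight of the edge $(x-e_i,x)$. Let $K(x,y)$ be the sum, over up-right paths from $x$ to $y$, of the product of the edge weights.

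For $a$ in an interval $I$ and $y\in\mathbb Z_+^2$, the stationary partition function $Z^a(y)$ is defined like $K(0,y)$, except that the weights on the horizontal and vertical axes are independent copies of $R^1$ and $R^2$. The four models of [CN] are as follows.

| Model | $(Y^1,Y^2)$ | $I$ | $R^1$ | $R^2$ | $e^{F(a)}$ | $e^{G(a)}$ |
|---|---|---|---|---|---|---|
| LG$(\mu)$ | $\gamma_\mu^{-1}(1,1)$ | $(0,\mu)$ | $1/\gamma_{\mu-a}$ | $1/\gamma_a$ | $\Gamma(\mu-a)$ | $\Gamma(a)$ |
| SW$(\mu)$ | $(\gamma_\mu,1)$ | $(0,\infty)$ | $\gamma_{\mu+a}$ | $1/\mathrm{Beta}(a,\mu)$ | $\Gamma(\mu+a)$ | $\frac{\Gamma(a)}{\Gamma(\mu+a)}$ |
| B$(\mu,\beta)$ | $(b,1-b)$ | $(0,\infty)$ | $\mathrm{Beta}(\mu+a,\beta)$ | $1/\mathrm{Beta}(a,\mu)$ | $\frac{\Gamma(\mu+a)}{\Gamma(\mu+\beta+a)}$ | $\frac{\Gamma(a)}{\Gamma(\mu+a)}$ |
| IB$(\mu,\beta)$ | $(\frac1b,\frac{1-b}{b})$ | $(0,\mu)$ | $1/\mathrm{Beta}(\mu-a,\beta)$ | $\gamma_{\mu+\beta-a}/\gamma_a$ | $\frac{\Gamma(\mu-a)}{\Gamma(\mu+\beta-a)}$ | $\Gamma(a)\Gamma(\mu+\beta-a)$ |

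The two gamma variables in the last row are independent. The extra rate parameter that [CN] allow in the first two models only multiplies $Z^a(y)$ by a deterministic constant.

The functions $F$ and $G$ describe exponential tilting. Multiplying the law of $R^1$ by $r^\lambda$ gives $e^{F(a+\lambda)-F(a)}$ times its law at parameter $a+\lambda$. The same holds for $R^2$, with $r^{-\lambda}$ and $G$. In particular $F''=\operatorname{Var}\log R^1$ and $G''=\operatorname{Var}\log R^2$.

Fix $\theta\in I$. For $x\in\mathbb R^2$ put
$$\Phi_x(a)=x_1F(a)-x_2G(a),\qquad \xi(x)=\tfrac12\Phi_x''(\theta),\qquad \tau(x)=\tfrac12\Phi_x'''(\theta).$$
By [CN, Lemma C.2],
$$\chi:=\tfrac12(F'''G''-F''G''')(\theta)>0 .$$
Hence $(\xi,\tau)$ is a linear coordinate system. The characteristic vector $(G''(\theta),F''(\theta))$ has coordinates $(0,\chi)$.

### 1.2 Previous results

Suppose that
$$y_N=(m_N,n_N)=N\,(G''(\theta),F''(\theta))+O(N^{2/3}).\tag{1}$$
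Extending Seppäläinen's work on LG [S], Chaumont and Noack [CN] proved
$$cN^{2/3}\le \operatorname{Var}\log Z^\theta(y_N)\le CN^{2/3},$$
and showed that the path fluctuates on scale $N^{2/3}$. See also [BRS] for the beta model. Noack and Sosoe [NS] bounded higher moments. Landon and Sosoe [LS] obtained upper tails and moment bounds of optimal order, and they report overlapping work of Emrah, Janjigian and Xie. These results identify neither a limit law nor the constant in the variance.

One-point Tracy–Widom limits for the models without boundary are known for LG [BCR, BCD] and, in certain ranges of parameters or directions, for SW [CSS, OO] and B [BC, OPR]. For IB the limit was derived from a conjectural formula in [TL], and I know of no earlier proof. Baik–Rains limits are known for the KPZ equation [BCFV] and the O'Connell–Yor polymer [IS].

Among positive-temperature polymers, convergence to the directed landscape is known for the KPZ equation [W], the O'Connell–Yor polymer [DZ], and LG in the diagonal direction [Z]. Virág and Wu [VW] give a common approach to the Airy sheet limits of these three models.

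### 1.3 New results

Let $\mathcal L$ be the directed landscape [DOV], a random continuous function on $\mathbb R^4_\uparrow=\{(x,s;y,t):s<t\}$. For real $N\ge1$ define
$$\ell(x,y)=\log K(x,y)-\Phi'_{y-x}(\theta),\qquad \pi_N(x)=\bigl(N^{-2/3}\xi(x),\,N^{-1}\tau(x)\bigr),$$
$$\mathcal L^N(\pi_Nx;\pi_Ny)=N^{-1/3}\ell(x,y).$$
We interpolate $\ell$ multilinearly between lattice points. On each compact subset of $\mathbb R^4_\uparrow$, the function $\mathcal L^N$ is then finite and continuous for large $N$.

**Theorem 1.** *For each of the four models, all $\mu,\beta>0$ and all $\theta\in I$, the field $\mathcal L^N$ converges in law to $\mathcal L$, uniformly on compact subsets of $\mathbb R^4_\uparrow$.*

In particular, $\ell(0,y)/\tau(y)^{1/3}$ converges to the GUE Tracy–Widom law along the characteristic ray. As $\theta$ varies, this covers every direction in the open quadrant for LG, SW and IB. For B it covers $y_1/y_2>\mu/\beta$, and exchanging the axes covers $y_1/y_2<\mu/\beta$. The one remaining direction is the mean velocity of the beta random walk.

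Let $W$ be a two-sided Brownian motion with $W(0)=0$ and variance $2$ per unit length, independent of everything else. Put
$$\mathrm{BR}_w=\max_x\,[W(x)+\mathcal L(x,0;w,1)],\qquad X=\operatorname*{argmax}_x\,[W(x)+\mathcal L(x,0;0,1)].$$
The laws of $\mathrm{BR}_w$ form the Baik–Rains family, and $\operatorname{Var}\mathrm{BR}_0\approx1.1504$.

**Theorem 2.** *In any of the four models, assume (1) and $\xi(y_N)/(\chi N)^{2/3}\to w$.*

*(a) In law and with all moments,*
$$\frac{\log Z^\theta(y_N)-\mathbb E\log Z^\theta(y_N)}{(\chi N)^{1/3}}\longrightarrow \mathrm{BR}_w .$$
*In particular,*
$$\lim_{N\to\infty}N^{-2/3}\operatorname{Var}\log Z^\theta(y_N)=\chi^{2/3}\operatorname{Var}\mathrm{BR}_w .$$

*(b) Let $0<\rho<1$. Let $v_N$ be the horizontal coordinate of the first (or last) point of the stationary polymer path on row $\lfloor\rho n_N\rfloor$. Under the annealed measure,*
$$\frac{F''(\theta)\,(v_N-\rho m_N)}{2(\chi N)^{2/3}}\ \Longrightarrow\ (1-\rho)w+(1-\rho)^{2/3}X .$$

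Under (1), the ratio $\xi(y_N)/(\chi N)^{2/3}$ is bounded. So, for fixed parameters, Theorem 2 describes every subsequential limit under the hypothesis of [CN]. To my knowledge, both theorems are new for SW, B and IB. For LG, Theorem 1 extends [Z] to all directions.

### 1.4 Quoted results

Write $\mathcal L_t(x,y)=\mathcal L(x,0;y,t)$. For independent random functions, write
$$(A\circ A')(x,y)=\sup_{z\in\mathbb Q}\,[A(x,z)+A'(z,y)].$$
We use the following standard facts [DOV, §10; DV].

- The landscape is translation invariant in law, has independent increments over disjoint time intervals, and satisfies the metric composition law. Together with the laws of the sheets $\mathcal L_t$, the last two properties determine its law. In particular $\mathcal L_s\circ\mathcal L_t\overset d=\mathcal L_{s+t}$.
- As a process, $\mathcal L_t(x,y)$ has the same law as each of $t^{1/3}\mathcal L_1(t^{-2/3}x,t^{-2/3}y)$, $\mathcal L_t(y,x)$ and $\mathcal L_t(-x,-y)$. For fixed $y$ it decays parabolically in $x$.

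The variable $\mathrm{BR}_0$ has the Baik–Rains law [CFS], which has mean zero [BR]. By translation and scaling,
$$\mathbb E\sup_x\,[W(x)+\mathcal L_t(x,y)]=0\qquad(y\in\mathbb R,\ t>0).\tag{2}$$

For independent standard Brownian motions $B_k$, the O'Connell–Yor partition function is
$$O(s,i;t,j)=\int_{s=t_{i-1}<t_i<\dots<t_j=t}\exp\Bigl(\sum_{k=i}^j[B_k(t_k)-B_k(t_{k-1})]\Bigr)\,dt_i\cdots dt_{j-1}.$$
Let $\Psi=\Gamma'/\Gamma$.

**Theorem OY.** *Fix $a>0$ and let $\sigma^3=-\Psi''(a)/2$. Put $s=2\sigma^2n^{2/3}x$ and $t=n\Psi'(a)+2\sigma^2n^{2/3}y$. As $n\to\infty$, locally uniformly in $(x,y)$,*
$$\frac{\log O(s,0;t,n)-a(t-s)+n\Psi(a)}{\sigma n^{1/3}}\ \Longrightarrow\ \mathcal L_1(x,y).$$

This is the fixed-time case of Theorem 7.4 in the first arXiv version of Dauvergne–Zhang [DZ], which builds on Virág [V]. Their later version refers to the first for this application. The result also appears as [VW, Theorem 5.3], with a different proof that uses an announced tightness result. It is the only scaling limit of a polymer that we assume.

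### 1.5 Outline

Sections 2 and 3 show that $\mathcal L^N$ is tight and that every limit point $M$ satisfies (2). It follows that a stochastic inequality between $M$ and $\mathcal L$, in either direction, forces equality in law. Section 4 proves inequalities that link three different polymers. Section 5 uses them to pass from O'Connell–Yor to LG, then to SW, and then to B and IB.

## 2. Stationary estimates

Throughout, $N$ is large, $\mathbb N=\{1,2,\dots\}$, and $a$ ranges over a fixed compact neighbourhood of $\theta$ in $I$. Constants are uniform in $a$. Put
$$h^a(x,y)=\log Z^a(y)-\log Z^a(x)-\Phi'_{y-x}(a).$$

By [CN, Proposition 2.3], the ratios of $Z^a$ across the edges of a down-right path are independent, with the laws of $R^1$ and $R^2$. Hence $Z^a(x+\cdot)/Z^a(x)$ is a copy of $Z^a$. The variable $h^a(x,y)$ is centred, and its law depends only on $y-x$. Along a row, column or antidiagonal, $h^a$ is a centred random walk. Its maximal displacement over $k$ steps has $L^p$ norm at most $C_p\sqrt k$. Also,
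$$K(x,y)\le Z^a(y)/Z^a(x)\qquad(x,y\in\mathbb N^2).\tag{3}$$

Call an event depending on $N$ and $s\in[1,N^{1/10}]$ *likely* if its complement has probability at most $C_ps^{-p}$ for every $p$. We use the following principle.

**(T)** If $\{\zeta\le Cs^2\}$ is likely and $\|\zeta\|_p\le C_pN^2$ for all $p$, then $\|\zeta_+\|_p\le C_p$ for all $p$.

To see this, integrate the tail up to $s=N^{1/10}$ and use Cauchy–Schwarz beyond that. The bound $C_pN^2$ will always hold. Indeed, a log partition function in a box of side $O(N)$ is bounded in absolute value by $CN$ plus the sum of $|\log(\text{weight})|$ over the box.

For $y\in\mathbb N^2$, split $Z^a=H^a+V^a$ according to the first step:
$$H^a(y)=\sum_{i\ge1}Z^a(i,0)\,Y^2_{(i,1)}K((i,1),y),\qquad V^a(y)=\sum_{j\ge1}Z^a(0,j)\,Y^1_{(1,j)}K((1,j),y).\tag{4}$$
Couple the boundary weights by quantiles, so that $H^a$ increases and $V^a$ decreases in $a$. The next lemma is essentially in [LS] and follows the method of [EJS]. We include the short proof.

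**Lemma 3.** *(i) Let $y\in\mathbb N^2$, $|y|\le CN$ and $1\le s\le N^{1/10}$. If $\Phi_y''(a)\le-sN^{2/3}$, then*
$$\mathbb P\bigl(V^a(y)<4H^a(y)\bigr)\le6e^{-cs^3}.$$
*If $\Phi_y''(a)\ge sN^{2/3}$, the same holds with $H$ and $V$ exchanged.*

*(ii) For all $x,y\in\mathbb Z_+^2$ and $p\ge1$,*
$$\|h^a(x,y)\|_p\le C_p\bigl(|\Phi''_{y-x}(a)|^{1/2}+|y-x|^{1/3}\bigr).$$

*Proof.* We start from the Rains–EJS identity
$$\mathbb E\bigl(H^a(y)+V^{a'}(y)\bigr)^{a'-a}=e^{\Phi_y(a')-\Phi_y(a)}.\tag{5}$$
To prove it, factor the partition function as its value at $(y_1,0)$ times $y_2$ vertical ratios. The power $a'-a$ of the first factor tilts the horizontal parameter from $a$ to $a'$ and contributes $e^{y_1(F(a')-F(a))}$. The tilted model is stationary, so the ratios contribute $e^{y_2(G(a)-G(a'))}$.

(i) Drop $y$ from the notation. Take $\lambda=c_0sN^{-1/3}$, with $c_0$ so small that $\Phi''\le-sN^{2/3}/2$ on $[a,a+2\lambda]$. Put
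$$r=\frac{\Phi(a+2\lambda)-\Phi(a)}{2\lambda},\qquad D=\Phi(a+2\lambda)-2\Phi(a+\lambda)+\Phi(a)\le-\tfrac12c_0^2s^3 .$$
Apply Markov's inequality and (5) to the pairs $(a+\lambda,a+2\lambda)$ and $(a+\lambda,a)$. This gives
$$\mathbb P(H^{a+\lambda}\ge e^r)\le e^{D/2},\qquad \mathbb P(H^{a+\lambda}+V^a\le5e^r)\le5e^{D/2}.$$
Outside these two events,
$$V^a\ge4e^r\ge4H^a.\tag{6}$$
For the second assertion, argue in the same way with the pairs $(a-2\lambda,a-\lambda)$ and $(a,a-\lambda)$, and with $r=(\Phi(a)-\Phi(a-2\lambda))/(2\lambda)$.

(ii) First let $x=0$, $|\Phi_y''(a)|\le C$ and $N=|y|$. With $\lambda=N^{-1/3}$,
$$(Z^a)^\lambda\le(H^a+V^{a+\lambda})^\lambda+(H^{a-\lambda}+V^a)^\lambda .$$
So (5) and Taylor's formula give $\mathbb Ee^{\lambda h^a(0,y)}\le C$.

For the lower tail, apply (6) at $y'=y+\lceil CsN^{2/3}\rceil e_2$, where $r\ge\Phi'_{y'}(a)-C's^2N^{1/3}$. The random walk increment $h^a(y,y')$ is likely at most $s^2N^{1/3}$. Hence $h^a(0,y)\ge-C''s^2N^{1/3}$ is likely, and (T) applies.

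In general, write $y-x=v+ke_1$, where $\pm v\in\mathbb Z_+^2$, $|\Phi_v''(a)|\le C$, $|v|\le C|y-x|$ and $|k|\le C(1+|\Phi''_{y-x}(a)|)$. Combine the case just proved with the random walk bound. ∎

## 3. Tightness and limit points

We repeatedly use the beta–gamma property. If $g_1,g_2$ are independent gamma variables, then $g_1+g_2$ and $g_1/(g_1+g_2)$ are independent gamma and beta variables.

The first lemma reverses paths. For the beta model it is a form of the time reversal of Dirichlet environments; see [ST].

**Lemma 4.** *Given a finite box, there are, on an extended probability space, positive variables $g_x$ and a copy $K'$ of $K$ such that*
$$K(x,y)=\frac{g_x}{g_y}K'(-y,-x)$$
*for $x,y$ in the box. Each $\log g_x$ has a fixed law with all moments finite.*

*Proof.* It suffices to find $g$ such that the pairs $(Y^i_{x+e_i}\,g_{x+e_i}/g_x)_{i=1,2}$ are i.i.d. with the original law. For SW take $g=1$. For LG take $g_x=1/Y^1_x$.

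For the other two models, let $b_x$ be the beta variable at $x$, and let $(u,v)$ be a basis of $\mathbb Z^2$. Say that $iu+jv$ has level $i+j$. On a level far above the box, take fresh i.i.d. variables $A_x\sim\gamma_{\mu+\beta}$. On lower levels define recursively
$$A_x=A_{x+u}b_{x+u}+A_{x+v}(1-b_{x+v}),\qquad b_x^*=A_{x+u}b_{x+u}/A_x .$$
Apply the beta–gamma property level by level. On each level the $A_x$ are i.i.d. copies of $\gamma_{\mu+\beta}$, independent of the $b^*$ on that level and above. All the $b_x^*$ are i.i.d. Beta$(\mu,\beta)$.

For B take $(u,v)=(e_1,e_2)$ and $g=A$. The new pair is $(b_x^*,1-b_x^*)$. For IB take $(u,v)=(-e_1,e_2-e_1)$ and $g_x=A_xb_x$. The new pair is $(1,1-b^*_{x+e_1})/b^*_{x+e_1}$. ∎

Call $y$ *regular* if $\pi_N(y)$ lies in a fixed compact subset of $\mathbb R\times(0,\infty)$. Constants may depend on that set. Put $d(x)=|\xi(x)|^{1/2}+|x|^{1/3}$. The next proof uses the method of comparison with stationary models, as in [CP, BSS].

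**Lemma 5.** *For regular lattice points $y,z$ and all $p\ge1$,*
$$\|\ell(0,y)\|_p\le C_pN^{1/3},\qquad \|\ell(0,z)-\ell(0,y)\|_p\le C_p\,d(z-y).$$

*Proof.* By translation we may use the source $\mathbf 1=(1,1)$. Write $k(z)=K(\mathbf 1,z)$ and $\ell(z)=\ell(\mathbf 1,z)$.

*Step 1: comparison.* Let $a_\pm=\theta\pm C_1sN^{-1/3}$, with $C_1$ so large that $\pm\Phi_y''(a_\pm)\ge sN^{2/3}$. By Lemma 3(i), it is likely that $Z^{a_+}(y)\le2H^{a_+}(y)$ and $Z^{a_-}(y)\le2V^{a_-}(y)$. We claim that on this event
$$\frac{k(z)}{k(y)}\le2\sum_\pm\frac{Z^{a_\pm}(z)}{Z^{a_\pm}(y)}\qquad\text{for all }z\in\mathbb N^2\text{ with }z_1\ge y_1\text{ or }z_2\ge y_2.\tag{7}$$

Suppose $z$ is weakly southeast of $y$. A path from $\mathbf 1$ to $z$ meets every path from $(i,1)$ to $y$. Exchanging their tails gives
$$k(z)K((i,1),y)\le k(y)K((i,1),z).$$
By (4), $k(z)/k(y)\le H^{a_+}(z)/H^{a_+}(y)$, and (7) follows. If $z$ is weakly northwest of $y$, use $V^{a_-}$ instead.

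In particular, (7) holds at all points $z'\in\mathbb N^2$ of the antidiagonal through $y$. For $z$ northeast of $y$ we have $k(z)=\sum_{z'}k(z')K(z',z)$ and $Z^a(z)\ge\sum_{z'}Z^a(z')K(z',z)$. This proves the claim.

Taking logarithms in (7),
$$\ell(z)-\ell(y)\le\log4+\max_\pm\bigl[h^{a_\pm}(y,z)+\Phi'_{z-y}(a_\pm)-\Phi'_{z-y}(\theta)\bigr].\tag{8}$$
Let $z\ne y$ be regular and $d=d(z-y)$, so that $1\le d\le CN^{1/3}$. On $[a_-,a_+]$,
$$|\Phi''_{z-y}|\le2d^2+CsN^{-1/3}d^3\le Csd^2 .$$
Thus the deterministic term in (8) is at most $Cs^2d$. By Lemma 3(ii), the random term has $L^p$ norm at most $C_ps^{1/2}d$. By (T),
$$\|(\ell(z)-\ell(y))_+\|_p\le C_p\,d(z-y)\qquad\text{if }z_1\ge y_1\text{ or }z_2\ge y_2.\tag{9}$$

*Step 2: one point.* The bound on $\ell(y)_+$ follows from (3) and Lemma 3(ii).

For the lower tail let $u=\lceil C_2sN^{2/3}\rceil$. By [CN, Lemma 5.1], the quenched probability that the stationary path to $y$ takes more than $u$ steps on the horizontal axis has the law of $(H^\theta/Z^\theta)(y-ue_1)$. The analogous statement holds for the vertical axis. For large $C_2$, Lemma 3(i) therefore shows that the terms with $i,j\le u$ in (4) likely carry at least $3/5$ of $Z^\theta(y)$.

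By (8) and the maximal bound for random walks, it is likely that
$$\max_{r=1,2}\ \max_{0\le i\le u}\,[\ell(y-ie_r)-\ell(y)]\le Cs^2N^{1/3}.$$
By Lemma 4, the same holds for $\ell(\mathbf 1+ie_r,y)-\ell(\mathbf 1,y)$. Here we use that the maximum of $O(N)$ variables with uniformly bounded moments of every order is likely at most $N^{1/3}$.

The same observation controls the factors $Y$ in (4). The centred boundary walks are likely at most $s^2N^{1/3}$ during their first $u$ steps. Hence it is likely that
$$h^\theta(0,y)\le\ell(y)+Cs^2N^{1/3}.$$
Lemma 3(ii) and (T) now give $\|\ell(y)\|_p\le C_pN^{1/3}$.

*Step 3: the remaining increments.* Let $z$ be strictly southwest of $y$. Choose $z'$ on the row of $z$ with $y-z'\in\mathbb Z_+^2$ and $|\xi(y-z')|\le C$. Then $z'$ is regular for a larger compact set, $d(z-z')\le Cd(z-y)$, and $|y-z'|\le C|y-z|$. By superadditivity,
$$\ell(z)-\ell(y)\le[\ell(z)-\ell(z')]-\ell(z',y).$$
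Apply (9) to the bracket, and Step 2 at scale $|y-z'|$ to the last term. Thus (9) holds for all regular $y,z$. Exchanging $y$ and $z$ finishes the proof. ∎

**Proposition 6.** *The family $\mathcal L^N$ is tight for locally uniform convergence. Suppose it converges to $M$ along a sequence $N\to\infty$, and write $M_t(x,y)=M(x,0;y,t)$.*

*(a) $M$ is translation invariant in law and has independent increments over time intervals with disjoint interiors.*

*(b) For fixed $x,y$ and $r<s<t$, almost surely*
$$M(x,r;y,t)=\sup_z\,[M(x,r;z,s)+M(z,s;y,t)].$$

*(c) If $\pi_N(y_N)\to(y,t)$ with $t>0$, then along the same sequence*
$$N^{-1/3}h^\theta(0,y_N)\longrightarrow\sup_x\,[W(x)+M_t(x,y)]$$
*in law and with all moments. In particular, the limit has mean zero.*

*Proof.* Lemma 4 transfers the increment bound of Lemma 5 to the starting point. For bounded $\pi_Nx$ we have $N^{-1/3}d(x)\le C|\pi_Nx|^{1/3}$. Hence, locally on $\mathbb R^4_\uparrow$,
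$$\|\mathcal L^N(q)\|_p\le C_p,\qquad\|\mathcal L^N(q)-\mathcal L^N(q')\|_p\le C_p|q-q'|^{1/3}.$$
Multilinear interpolation preserves these bounds. The Kolmogorov–Chentsov criterion gives tightness.

(a) The law of $\mathcal L^N$ is invariant under translations by $\pi_N(\mathbb Z^2)$, and these sets become dense. When $\pi_Nx$ is bounded, $x_2=F''(\theta)\tau(x)/\chi+O(N^{2/3})$. So on compact sets, separated time intervals use disjoint sets of rows for large $N$. This gives independence, which extends to adjacent intervals by continuity.

(b) Take lattice points $x_N,z_N,y_N$ whose images under $\pi_N$ tend to $(x,r),(0,s),(y,t)$. With $z^k=z_N+k(e_1-e_2)$,
$$K(x_N,y_N)=\sum_kK(x_N,z^k)K(z^k,y_N).$$
This sum has $O(N)$ nonzero terms, so on the logarithmic scale $N^{1/3}$ it can be replaced by its largest term. The terms with $|k|\le AN^{2/3}$ give in the limit the maximum over a compact interval of $z$. That interval increases to $\mathbb R$ as $A\to\infty$.

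To bound the other terms, place the corner of the stationary model at $x_N-\mathbf 1$. For $k\ge0$ put $a=\theta-N^{-1/3}$. By (3),
$$\ell(x_N,z^k)+\ell(z^k,y_N)\le h^a(x_N,z^k)+h^\theta(z^k,y_N)+\Phi'_{z^k-x_N}(a)-\Phi'_{z^k-x_N}(\theta).$$
At $k=0$ the right side is $O(N^{1/3})$ in $L^2$. As $k$ increases, it changes by two centred random walks and a drift of at most $-cN^{-1/3}$ per step, because $F''+G''>0$.

Apply Kolmogorov's maximal inequality on the blocks $2^jAN^{2/3}\le k\le2^{j+1}AN^{2/3}$, $j\ge0$. Outside an event of probability $C/A$, the right side is at most $-c'AN^{1/3}$ for all $k\ge AN^{2/3}$. For $k<0$ use $a=\theta+N^{-1/3}$. Let $N\to\infty$ and then $A\to\infty$.

(c) The centred boundary walk has variance $2|\xi(x)|$ at a point $x$ of either axis, and it is independent of the bulk. After rescaling it converges to $W$.

Restrict (4) to boundary points with $|\xi|\le AN^{2/3}$. The centred and rescaled logarithm of the restricted sum converges to $\max_{|x|\le A}[W(x)+M_t(x,y)]$. By Step 2 of Lemma 5, the restricted sum is at least $\frac35Z^\theta(y_N)$ with probability tending to $1$ as $N\to\infty$ and then $A\to\infty$. This proves convergence in law. Lemma 3(ii) gives convergence of moments. ∎

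## 4. An inequality linking three polymers

Let SW$^{\mathsf T}(\beta)$ be SW$(\beta)$ with the axes exchanged, so that its weights are $(1,\gamma_\beta)$. We consider three triples of models, labelled $12$, $13$ and $23$.

| Case | Model 12 | Model 13 | Model 23 |
|---|---|---|---|
| I | SW$(\mu)$ | LG$(\nu)$ | LG$(\mu+\nu)$ |
| II | B$(\mu,\beta)$ | SW$(\mu+\beta)$ | SW$(\beta)$ |
| III | LG$(\mu+\beta)$ | IB$(\mu,\beta)$ | SW$^{\mathsf T}(\beta)$ |

Define random linear maps of a vector $(z_0,z_1,\dots)$, each of which changes only $z_k$:

- $S_k$ sets $z_k\leftarrow Y^1z_{k-1}+Y^2z_k$, with weights from model 12.
- $T_k$ sets $z_k\leftarrow Y^1z_{k-1}+Y^2z_{k+1}$, with weights from model 13.
- $U_k$ sets $z_k\leftarrow Y^1z_{k-1}+Y^2z_{k+1}$, with weights from model 23.

Every application uses fresh independent weights. The following star–triangle relation is in the spirit of Lusztig's braid move for positive matrices and of the parameter swaps in [P].

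**Lemma 7.** *In each case, applying $S_1,T_2,U_1$ in this order gives a random linear map with the same law as applying $U_2,T_1,S_2$.*

*Proof.* *Case I.* Let $g_1,g_2,g_3$ be the gamma variables in $S,T,U$ for the first order. Their shapes are $\mu,\nu,\mu+\nu$. For the second order, use in $S,T,U$ the variables
$$g_1'=\frac{g_1g_3}{g_1+g_2},\qquad g_2'=\frac{g_2g_3}{g_1+g_2},\qquad g_3'=g_1+g_2 .$$
By the beta–gamma property, these have the same joint law. Both orders replace $(z_1,z_2)$ by
$$\Bigl(\frac{(g_1+g_2)z_0+z_1+z_3}{g_2g_3},\ \frac{g_1z_0+z_1+z_3}{g_2}\Bigr).$$

In the other two cases, take independent gamma variables $g_1,g_2,g_3$ with shapes $\mu,\beta,\beta$. We give the weights for the first order. For the second order, exchange $g_2$ and $g_3$. The beta–gamma property gives the required independence in both orders.

*Case II.* Use $b=g_1/(g_1+g_2)$ in $S$, the gamma variable $g_1+g_2$ in $T$, and $g_3$ in $U$. Both orders replace $(z_1,z_2)$ by $(g_3z_0+\zeta,\ \zeta)$, where $\zeta=g_1z_0+g_2z_1+z_3$.

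*Case III.* Use the gamma variable $g_1+g_2$ in $S$, $b=g_1/(g_1+g_2)$ in $T$, and $g_3$ in $U$. Both orders replace $(z_1,z_2)$ by $(z_0+g_3\zeta,\ \zeta)$, where $\zeta=(z_0+z_1+g_2z_3)/g_1$. ∎

For random arrays with a countable index set and values in $(-\infty,\infty]$, write $A\preceq A'$ if they can be coupled so that $A\le A'$ entrywise. This relation is transitive and is preserved by $\circ$ with an independent array. It also passes to limits of finite-dimensional laws, by compactness of the set of probability measures on a countable power of $[-\infty,\infty]$.

For $i\ge0$ and $j\ge1$ put
$$\widehat K(i,j)=Y^1_{(1,-i)}\,K\bigl((1,-i),(j,0)\bigr).$$

**Proposition 8.** *In each case, with models 12 and 23 independent,*
$$\Bigl(\sum_{k\ge0}K_{12}\bigl((i,-i),(k,0)\bigr)\,\widehat K_{23}(k,j)\Bigr)_{i\ge0,\,j\ge1}\ \preceq\ \bigl(\widehat K_{13}(i,j)\bigr)_{i\ge0,\,j\ge1}.\tag{10}$$

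*Proof.* Consider words of length $3n$ in the letters $1,2,3$. Site $k\in\{0,\dots,3n\}$ is the position just after the first $k$ letters. Transform $1^n2^n3^n$ into $3^n2^n1^n$ by adjacent exchanges $12\to21$, $13\to31$ and $23\to32$. When such an exchange occurs across site $k$, apply $S_k$, $T_k$ or $U_k$ respectively.

The law of the resulting linear map does not depend on the sequence of exchanges. Indeed, any two sequences are reduced words for the same permutation, so they are connected by commutations and braid moves. Maps at sites at distance at least two commute. A braid move exchanges three letters pairwise, so it acts on a subword $123$, and Lemma 7 applies.

Next we identify the map given by exchanging two whole blocks.

- For $1^n3^n\to3^n1^n$, label a site preceded by $p$ ones and $q$ threes with the lattice point $(q,-p)$. Each exchange is then the polymer recursion $z(x)=Y^1_xz(x-e_1)+Y^2_xz(x-e_2)$. For $0\le i<n$ and $1\le j<n$, the matrix entry from input site $i$ to output site $j$ is $\widehat K_{13}(i,j)$.
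- For $2^n3^n\to3^n2^n$, the same labelling gives $\widehat K_{23}(i,j)$.
- For $1^n2^n\to2^n1^n$, label a site preceded by $p$ ones and $q$ twos with $(p+q,-p)$. Again each exchange is the polymer recursion. For $0\le i,k<n$, the entry from site $i$ to site $k$ is $K_{12}((i,-i),(k,0))$.

Now compute the entries with $0\le i<n$ and $1\le j<n$ along two routes. The first route is
$$1^n2^n3^n\to1^n3^n2^n\to3^n1^n2^n\to3^n2^n1^n .$$
Its first and last stages neither read nor change sites below $n$. So the entry is $\widehat K_{13}(i,j)$. The second route is
$$1^n2^n3^n\to2^n1^n3^n\to2^n3^n1^n\to3^n2^n1^n .$$
Its middle stage does not change sites below $n$, and all coefficients are nonnegative. So the entry is at least
$$\sum_{k<n}K_{12}((i,-i),(k,0))\,\widehat K_{23}(k,j).$$
The two matrices have the same law. Let $n\to\infty$. ∎

Put $O_i(t)=O(0,-i;t,0)$, and let $\widetilde O$ be an independent copy of $O$.

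**Corollary 9.** *For the model LG$(\nu)$,*
$$\Bigl(\int_0^\infty e^{-\nu t}\,O_i(t)\,\widetilde O_{j-1}(t)\,dt\Bigr)_{i\ge0,\,j\ge1}\ \preceq\ \bigl(\widehat K(i,j)\bigr)_{i\ge0,\,j\ge1}.\tag{11}$$

For $i=0$ and $j=1$ the two sides have the same law, by Dufresne's identity.

*Proof.* In Case I, fix $\nu$ and let $\mu\to\infty$. The variables $\log(\gamma_\mu/\mu)$ and $\log(\mu/\gamma_{\mu+\nu})$ have means $-\frac1{2\mu}+O(\mu^{-2})$ and $(\frac12-\nu)\mu^{-1}+O(\mu^{-2})$. Both have variance $\mu^{-1}+O(\mu^{-2})$ and fourth moment $O(\mu^{-2})$.

By the invariance principle, their partial sums over $\lfloor\mu t\rfloor$ terms converge to standard Brownian motions with drifts $-\frac12$ and $\frac12-\nu$. Apply this to the rows of model 12, read rightwards, and to the columns of model 23, read downwards from row $0$. Pass to a coupling in which the convergence is almost sure.

A path counted by $K_{12}((i,-i),(k,0))$ has $k-i$ random weights and changes row $i$ times. A path counted by $\widehat K_{23}(k,j)$ has $k+j$ weights and changes column $j-1$ times after entering column $1$. The sums over the positions of these changes are Riemann sums. With $k=\lfloor\mu t\rfloor$, we obtain
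$$\mu^{-k}K_{12}((i,-i),(k,0))\to e^{-t/2}O_i(t),\qquad \mu^{k+1}\widehat K_{23}(k,j)\to e^{(1/2-\nu)t}\widetilde O_{j-1}(t),$$
for all $i,j$, locally uniformly in $t$. In the second limit the path is read backwards, and column $q$ becomes level $1-q$.

Keep only the terms $k\le\mu T$ in (10). The right side of (10) does not depend on $\mu$. Let $\mu\to\infty$ and then $T\to\infty$. ∎

## 5. Proof of Theorem 1

By Proposition 6, it suffices to identify each limit point $M$. We regard sheets as arrays indexed by $\mathbb Q^2$.

### 5.1 Two lemmas on limit points

**Lemma 10 (rigidity).** *Suppose that $M_t\preceq\mathcal L_t$ for all $t>0$, or that $\mathcal L_t\preceq M_t$ for all $t>0$. Then $M\overset d=\mathcal L$.*

*Proof.* Fix $t$. Couple the two sheets in the given order and call them $A\le A'$. Both are continuous. Take $W$ independent of the pair, and fix $y\in\mathbb Q$.

By (2) and Proposition 6(c), the ordered variables
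$$\sup_x\,[W(x)+A(x,y)]\le\sup_x\,[W(x)+A'(x,y)]$$
both have mean zero. So they are finite and equal almost surely.

Fix a rational $x_0\ne0$. Let $f$ be a tent function with peak $f(x_0)=1$ and compact support avoiding $0$. By the Cameron–Martin theorem, the equality remains almost surely true when $W$ is replaced by $W+kf$, for every $k\in\mathbb N$. Subtract $k$ from both sides. The function $W+A(\cdot,y)$ is continuous and bounded above, so
$$\lim_{k\to\infty}\ \sup_x\,[W(x)+A(x,y)+k(f(x)-1)]=W(x_0)+A(x_0,y).$$
The same holds for $A'$. Hence $A(x_0,y)=A'(x_0,y)$ almost surely, and $A=A'$ by continuity.

Thus $M_t\overset d=\mathcal L_t$ for all $t$. Proposition 6(a) and (b) now determine all finite-dimensional laws of $M$. ∎

**Lemma 11 (cancellation).** *Suppose there is $c>0$ such that $M_t\circ\mathcal L_{ct}\preceq\mathcal L_{(1+c)t}$ for all $t>0$. Then $M\overset d=\mathcal L$.*

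*Proof.* We claim that $M_{nt}\circ\mathcal L_{ct}\preceq\mathcal L_{(n+c)t}$ for all $n\ge1$. The case $n=1$ is the hypothesis. For $n\ge2$, Proposition 6 and induction give
$$M_{nt}\circ\mathcal L_{ct}\overset d=M_{(n-1)t}\circ M_t\circ\mathcal L_{ct}\preceq M_{(n-1)t}\circ\mathcal L_{ct}\circ\mathcal L_t\preceq\mathcal L_{(n-1+c)t}\circ\mathcal L_t\overset d=\mathcal L_{(n+c)t}.$$
Take $t=T/n$ and keep only $z=y$ in the supremum on the left:
$$\bigl(M_T(x,y)+\mathcal L_{cT/n}(y,y)\bigr)_{x,y}\preceq\mathcal L_{T+cT/n}.$$
As $n\to\infty$, $\mathcal L_{cT/n}(y,y)\to0$ in probability, by scaling. Hence $M_T\preceq\mathcal L_T$, and Lemma 10 applies. ∎

### 5.2 The scaling limit of (10)

In each case, models 12 and 13 are taken at parameter $\theta$. In Cases I and II, model 23 is taken at parameter $\mu+\theta$, and we regard its $F$ and $G$ as functions of $\theta$.

In Case III put $F_{23}(\theta)=G_{\mathrm{SW}(\beta)}(\mu-\theta)$ and $G_{23}(\theta)=F_{\mathrm{SW}(\beta)}(\mu-\theta)$. Then
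$$\Phi^{23}_{(x_1,x_2)}(\theta)=-\Phi^{\mathrm{SW}(\beta)}_{(x_2,x_1)}(\mu-\theta).$$
So the rescaled field of model 23 is the spatial reflection of that of SW$(\beta)$ at parameter $\mu-\theta$, and it has the same $\chi$.

Define functions $\varphi_1,\varphi_2,\varphi_3$ of $\theta$ by the following table.

| Case | $e^{\varphi_1}$ | $e^{\varphi_2}$ | $e^{\varphi_3}$ |
|---|---|---|---|
| I | $\Gamma(\theta)$ | $\Gamma(\mu+\theta)$ | $\Gamma(\nu-\theta)$ |
| II | $\frac{\Gamma(\theta)}{\Gamma(\mu+\beta+\theta)}$ | $\frac{\Gamma(\mu+\theta)}{\Gamma(\mu+\beta+\theta)}$ | $\Gamma(\mu+\beta+\theta)$ |
| III | $\Gamma(\theta)\Gamma(\mu+\beta-\theta)$ | $\Gamma(\mu+\beta-\theta)$ | $\frac{\Gamma(\mu-\theta)}{\Gamma(\mu+\beta-\theta)}$ |

Comparison with Section 1.1 shows that, in every case,
$$(F_{12}+G_{12},F_{12})=(\varphi_1,\varphi_2),\qquad(G_{23},F_{23})=(\varphi_2,\varphi_3),\qquad(G_{13},F_{13})=(\varphi_1,\varphi_3).\tag{12}$$
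Put $\kappa_r=\varphi_r'''/\varphi_r''$. Positivity of $\chi$ for models 12 and 23 says exactly that $\kappa_1<\kappa_2<\kappa_3$. For $\rho>0$ put
$$i_r(x)=\bigl\lfloor2(\rho N+xN^{2/3})/\varphi_r''\bigr\rfloor .$$

**Lemma 12.** *Suppose the three rescaled fields converge along a common sequence to $M^{12},M^{23},M^{13}$. Then for all $\rho>0$,*
$$M^{12}_{\rho(\kappa_2-\kappa_1)}\circ M^{23}_{\rho(\kappa_3-\kappa_2)}\preceq M^{13}_{\rho(\kappa_3-\kappa_1)}.\tag{13}$$

*Proof.* In (10) take $i=i_1(x)$, $k=i_2(z)$ and $j=i_3(y)$. By (12), the functions $\Phi$ at the starting and ending points are as follows, up to the contribution of one lattice step:

- $i\varphi_1$ and $k\varphi_2$ in model 12;
- $k\varphi_2$ and $j\varphi_3$ in model 23;
- $i\varphi_1$ and $j\varphi_3$ in model 13.

So the centring terms of models 12 and 23 add up to that of model 13, with error $O(1)$.

A point with $\Phi=i_r(x)\varphi_r$ has $\xi=\rho N+xN^{2/3}+O(1)$ and $\tau=\rho\kappa_rN+O(N^{2/3})$. After a lattice translation in each model, the three rescaled free energies therefore converge to the three sheets in (13), evaluated at $(x,z)$, $(z,y)$ and $(x,y)$. The single extra weight in $\widehat K$ is negligible.

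Bound the sum in (10) below by its largest term with $z$ in a fixed finite subset of $\mathbb Q$. Pass to the limit, and then let the subset increase to $\mathbb Q$. ∎

### 5.3 The log-gamma polymer

Let $M$ be a limit point for LG$(\nu)$ at $\theta\in(0,\nu)$. Use $\varphi_1,\varphi_3$ from Case I, for which $\kappa_1<0<\kappa_3$. Put $t(z)=2(\rho N+zN^{2/3})$ and
$$A_N(x,z)=N^{-1/3}\inf_{t\in[t(z),\,t(z)+1]}\bigl[\log O_{i_1(x)}(t)-\theta t+i_1(x)\Psi(\theta)\bigr].$$
Define $\widetilde A_N(y,z)$ in the same way, using $\widetilde O$, $\nu-\theta$ and $i_3(y)-1$.

We claim that $A_N$ is bounded below by an array converging in finite-dimensional law to $\mathcal L_{-\rho\kappa_1}$. Let $n=i_1(0)-\lfloor N^{5/6}\rfloor$ and $s(x)=(i_1(x)-n)\Psi'(\theta)$. Restricting to paths that are on level $-n$ at time $s(x)$ gives
$$O_{i_1(x)}(t)\ge O\bigl(0,-i_1(x);s(x),-n\bigr)\cdot O\bigl(s(x),-n;t,0\bigr).$$

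The first factor spans about $N^{5/6}$ levels in the characteristic direction. By Theorem OY, its centred logarithm is $O(N^{5/18})$ in probability, which is negligible on scale $N^{1/3}$. For the second factor,
$$s(x)-s(0)=2xN^{2/3}+O(1),\qquad t-s(0)=n\Psi'(\theta)+2zN^{2/3}+O(1),$$
and $-n\Psi''(\theta)/(2N)\to-\rho\kappa_1$. Theorem OY and scaling prove the claim. Likewise, $\widetilde A_N$ is bounded below by an independent array converging to $\mathcal L_{\rho\kappa_3}$.

In (11) take $i=i_1(x)$ and $j=i_3(y)$, and restrict the integral to $[t(z),t(z)+1]$. The factor $e^{-\nu t}$ cancels $e^{\theta t}e^{(\nu-\theta)t}$. So the logarithm of the integral is at least
$$N^{1/3}\bigl[A_N(x,z)+\widetilde A_N(y,z)\bigr]-i\Psi(\theta)-(j-1)\Psi(\nu-\theta).$$
The last two terms equal $\Phi'_{(j-1,i)}(\theta)$, which is the centring for LG$(\nu)$.

Maximise over finitely many $z$ and pass to the limit as in Lemma 12. Using the symmetry of $\mathcal L_t$ in its two arguments, we get
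$$\mathcal L_{\rho(\kappa_3-\kappa_1)}\overset d=\mathcal L_{-\rho\kappa_1}\circ\mathcal L_{\rho\kappa_3}\preceq M_{\rho(\kappa_3-\kappa_1)}.$$
Since $\rho$ is arbitrary, Lemma 10 proves Theorem 1 for LG, for all parameters.

### 5.4 The other three models

*Strict-weak.* Given $\mu,\theta>0$, choose $\nu>\theta$ and use Case I. Models 13 and 23 are log-gamma polymers, so they converge to $\mathcal L$. For any limit point of model 12, (13) is the hypothesis of Lemma 11, with $c=(\kappa_3-\kappa_2)/(\kappa_2-\kappa_1)$.

*Beta.* Use Case II. Models 13 and 23 are strict-weak polymers, which we have just shown converge to $\mathcal L$. Lemma 11 applies again.

*Inverse-beta.* Use Case III. Model 12 is a log-gamma polymer and model 23 is a reflected strict-weak polymer, so both converge to $\mathcal L$. Then (13) gives $\mathcal L_t\preceq M^{13}_t$ for all $t$, and Lemma 10 applies.

This proves Theorem 1. ∎

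## 6. Proof of Theorem 2

The hypotheses give $\pi_{\chi N}(y_N)\to(w,1)$. Part (a) is therefore Proposition 6(c) at scale $\chi N$, with $M=\mathcal L$ by Theorem 1.

For (b), let $l=\lfloor\rho n_N\rfloor$. The quenched probability that the path leaves row $l$ at $(i,l)$ is proportional to
$$Z^\theta(i,l)\;Y^2_{(i,l+1)}\,K\bigl((i,l+1),y_N\bigr).$$
The process $i\mapsto\log Z^\theta(i,l)$ is a random walk independent of the weights above row $l$. Put $x=\xi(i,l)/(\chi N)^{2/3}$. Take the logarithm of the displayed weight, subtract a random constant not depending on $i$, and divide by $(\chi N)^{1/3}$. By Donsker's theorem and Theorem 1, the result converges in law, locally uniformly in $x$, to
$$W(x)+\mathcal L(x,\rho;w,1).$$

This function attains its maximum, by parabolic decay. The maximiser is almost surely unique, because the difference of the maxima over two disjoint compact intervals contains an independent Gaussian increment of $W$.

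By [CN, Theorem 1.5], the rescaled position of the path is tight under the annealed measure. Within a compact window, sites at a fixed positive distance from the maximiser have exponentially small relative weight, and there are only $O(N^{2/3})$ of them. Hence $\xi(v_N,l)/(\chi N)^{2/3}$ converges in law to the maximiser. By translation and scaling, the maximiser has the law of $w+(1-\rho)^{2/3}X$.

Finally,
$$\xi(v_N,l)=\rho\,\xi(y_N)+\tfrac12F''(\theta)(v_N-\rho m_N)+O(1),$$
which gives (b) for the last point on row $l$. The first point on row $l$ lies directly above the last point on row $l-1$, so the same argument covers it. ∎

## References

- [BC] G. Barraquand, I. Corwin, *Random-walk in Beta-distributed random environment*, arXiv:1503.04117.
- [BCD] G. Barraquand, I. Corwin, E. Dimitrov, *Fluctuations of the log-gamma polymer free energy with general parameters and slopes*, arXiv:2012.12316.
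- [BCFV] A. Borodin, I. Corwin, P. Ferrari, B. Vető, *Height fluctuations for the stationary KPZ equation*, Math. Phys. Anal. Geom. 18 (2015).
- [BCR] A. Borodin, I. Corwin, D. Remenik, *Log-gamma polymer free energy fluctuations via a Fredholm determinant identity*, Comm. Math. Phys. 324 (2013).
- [BR] J. Baik, E. Rains, *Limiting distributions for a polynuclear growth model with external sources*, J. Stat. Phys. 100 (2000).
- [BRS] M. Balázs, F. Rassoul-Agha, T. Seppäläinen, *Large deviations and wandering exponent for random walk in a dynamic beta environment*, arXiv:1801.08070.
- [BSS] R. Basu, T. Seppäläinen, X. Shen, *Temporal correlation in the inverse-gamma polymer*, Comm. Math. Phys. 405 (2024).
- [CFS] S. Chhita, P. Ferrari, H. Spohn, *Limit distributions for KPZ growth models with spatially homogeneous random initial conditions*, Ann. Appl. Probab. 28 (2018).
- [CN] H. Chaumont, C. Noack, *Fluctuation exponents for stationary exactly solvable lattice polymer models via a Mellin transform framework*, ALEA 15 (2018).
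- [CP] E. Cator, L. Pimentel, *On the local fluctuations of last-passage percolation models*, Stochastic Process. Appl. 125 (2015).
- [CSS] I. Corwin, T. Seppäläinen, H. Shen, *The strict-weak lattice polymer*, J. Stat. Phys. 160 (2015).
- [DOV] D. Dauvergne, J. Ortmann, B. Virág, *The directed landscape*, Acta Math. 229 (2022).
- [DV] D. Dauvergne, B. Virág, *The scaling limit of the longest increasing subsequence*, arXiv:2104.08210.
- [DZ] D. Dauvergne, L. Zhang, *Characterization of the directed landscape from the KPZ fixed point*, arXiv:2412.13032v1.
- [EJS] E. Emrah, C. Janjigian, T. Seppäläinen, *Right-tail moderate deviations in the exponential last-passage percolation*, arXiv:2004.04285.
- [IS] T. Imamura, T. Sasamoto, *Free energy distribution of the stationary O'Connell–Yor directed random polymer model*, J. Phys. A 50 (2017).
- [LS] B. Landon, P. Sosoe, *Upper tail bounds for stationary KPZ models*, arXiv:2208.01507.
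- [NS] C. Noack, P. Sosoe, *Concentration for integrable directed polymer models*, Ann. Inst. H. Poincaré Probab. Statist. 58 (2022).
- [OO] N. O'Connell, J. Ortmann, *Tracy–Widom asymptotics for a random polymer model with gamma-distributed weights*, Electron. J. Probab. 20 (2015).
- [OPR] G. Oviedo, G. Panizo, A. Ramírez, *Second order cubic corrections of large deviations for perturbed random walks*, arXiv:2108.02877.
- [P] L. Petrov, *Parameter permutation symmetry in particle systems and random polymers*, SIGMA 17 (2021).
- [S] T. Seppäläinen, *Scaling for a one-dimensional directed polymer with boundary conditions*, Ann. Probab. 40 (2012).
- [ST] C. Sabot, L. Tournier, *Random walks in Dirichlet environment: an overview*, arXiv:1601.08219.
- [TL] T. Thiery, P. Le Doussal, *On integrable directed polymer models on the square lattice*, J. Phys. A 48 (2015).
- [V] B. Virág, *The heat and the landscape I*, arXiv:2008.07241.
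- [VW] B. Virág, X. Wu, *Actions in the Airy line ensemble and convergence to the Airy sheet*, arXiv:2511.11207.
- [W] X. Wu, *The KPZ equation and the directed landscape*, arXiv:2301.00547.
- [Z] X. Zhang, *Convergence from the log-gamma polymer to the directed landscape*, arXiv:2505.05685.
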